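\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\tp}{{\scriptscriptstyle\mathsf{T}}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Der}{\mathcal{D}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\mdeg}{mdeg}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\allowdisplaybreaks

\begin{document}
\title[Minimal degree of the Grassmannian]{Minimal degree of the Grassmannian and varieties of subexponential degree}
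\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lim and Ye computed the degree of the Grassmannian in its projection matrix model. We show that this model is optimal among all algebraic models, up to a constant factor in the exponent: The least degree of an algebraic submanifold of a Euclidean space diffeomorphic to $\Gr(k,\R^n)$, or to $\Gr(k,\CC^n)$, is $2^{\Theta(k(n-k))}$. This follows from two theorems about arbitrary irreducible varieties. A variety of degree $d$ has codimension $O(\log d)$ in a scroll over a base of dimension $O(\log d)$. The Chern classes of the normal bundle of an affine variety of degree $d$ vanish beyond codimension $O(\log d)$. In both theorems the constants are absolute and the logarithmic order is best possible.
\end{abstract}

\maketitle

\section{Introduction}

To compute with subspaces one has to give them coordinates, and the usual choice is the projection model
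\begin{equation}\label{eq:proj}
\Gr(k,\R^n)\cong\{P\in\R^{n\times n} : P^\tp=P=P^2,\ \tr(P)=k\}.
\end{equation}
Devriendt, Friedman, Reinke, and Sturmfels \cite{DFRS} studied the degree of this affine variety, and Lim and Ye \cite{LY} found a formula for it. For fixed $k\ge3$ it is exponentially smaller than the degree of the Pl\"ucker embedding, which is put forward in \cite{LY} as a reason to prefer \eqref{eq:proj} and the equivalent involution model. It is nevertheless large. For $k=1$ it equals $2^{n-1}$, whereas the Pl\"ucker degree is $1$. One would like to know whether some other choice of affine coordinates does substantially better.

We will show that none does. A \emph{model} of a closed connected manifold $M$ will mean any semialgebraic smooth submanifold of any $\R^N$ that is diffeomorphic to $M$. This includes every nonsingular real algebraic set diffeomorphic to $M$. The \emph{degree} of a model is that of its Zariski closure in $\CC^N$, which may be singular. Models exist by Nash's theorem \cite{Nash}, and we write $\mdeg(M)$ for the least degree of one. In Theorem~\ref{thm:main} we prove that for $0<k<n$ and $\mathbb{F}=\R$ or $\CC$,
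\begin{equation}\label{eq:main}
2^{ck(n-k)}\le\mdeg\bigl(\Gr(k,\mathbb{F}^n)\bigr)\le 9^{k(n-k)},
\end{equation}
where $c>0$ is an absolute constant. The upper bound comes from the projection model.

Earlier optimality results for \eqref{eq:proj} concern the ambient dimension and are restricted to equivariant embeddings \cite{LY2,WY}. For the degree of an arbitrary model, the best lower bounds that we know of are linear in the dimension. They come from topology; for instance, a theorem of Karasev \cite{Karasev} on multiple points of continuous maps gives $\mdeg(\R\mathrm{P}^p)\ge(p+2)/2$ when $p+2$ is a power of two. The estimates of Betti numbers by Milnor \cite{Milnor} and of characteristic numbers by Laszlo and Viterbo \cite{LV} are informative when these numbers are very large for the dimension, which is not the case here. Kucharz and van Hamel \cite{KvH} use Stiefel--Whitney classes to obstruct algebraic realizations, but they bound the codimension of a nonsingular projective variety and not its degree.

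The lower bound in \eqref{eq:main} rests on two results that hold for all varieties. Let $X\subseteq\CC^N$ be irreducible of dimension $p$ and degree $d$. Theorem~\ref{thm:scroll} gives a rational map $x\mapsto\Lambda_x$ from $X$ to affine subspaces of $\CC^N$ with
\begin{equation}\label{eq:scroll}
x\in\Lambda_x,\qquad \dim\Lambda_x\le p+18\log_2d,\qquad \dim\{\Lambda_x : x\in X\}\le45\log_2d .
\end{equation}
There are two familiar kinds of varieties of low degree, namely, scrolls and varieties cut out by few equations. According to \eqref{eq:scroll}, every variety whose degree is subexponential in its dimension has small codimension in a scroll over a small base. The classical results of this type, from the theorem of del Pezzo and Bertini \cite{EH} to Ionescu's classification \cite{Ionescu}, are much more precise but assume a degree that is linear in $N$.

The second result, Theorem~\ref{thm:chern}, says that the normal bundle $\mathcal{N}$ of the smooth locus of $X$ satisfies
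\begin{equation}\label{eq:chern}
c_i(\mathcal{N})=0\qquad\text{for all }i>200\log_2d,
\end{equation}
in the integral Chow ring as well as in $K$-theory. Consequently a manifold with a nonzero dual Stiefel--Whitney class $\overline{w}_i$ has no model of degree less than $2^{i/200}$, and similarly for dual Pontryagin classes (Corollary~\ref{cor:nash}).

The starting point of the proofs is that, by B\'ezout's theorem, the second fundamental form of $X$ has slice rank $O(\log d)$. The main difficulty is to integrate this infinitesimal statement while losing only a constant factor, since the subspaces that exhibit low slice rank need be neither unique nor integrable. We do so in Section~\ref{sec:family}. We then prove \eqref{eq:scroll}, \eqref{eq:chern}, and \eqref{eq:main} in Sections~\ref{sec:scroll}, \ref{sec:normal}, and \ref{sec:grass} respectively.

\subsection{Consequences for computation}

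The degree of a model is the number of complex solutions of a general square linear system on it, and hence the size of a witness set in numerical algebraic geometry. By \eqref{eq:main}, no change of model brings this number below an exponential in $k(n-k)$, even if one adds auxiliary variables, gives up equivariance, or uses inequalities to select a component. The obstruction lies in the tangent bundle and not in the dimension alone, since a sphere of any dimension has a model of degree two.

\section{Notations and background}

Throughout, $\Bbbk$ is $\R$ or $\CC$, and an irreducible variety defined over $\Bbbk$ is understood to be irreducible over $\CC$. For operators on a Hermitian space we write $\langle A,B\rangle=\tr(AB^*)$ and $\|A\|^2=\langle A,A\rangle$, and $\preceq$ denotes the positive semidefinite order.

\subsection{Linear algebra}

The distance between two subspaces of a finite-dimensional vector space $V$ is
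\[
\dist(S,S')\coloneqq\dim(S+S')-\dim(S\cap S').
\]
A basis $e_1,\dots,e_N$ of $V$ and weights $f_1,\dots,f_N\in[0,1]$ define a \emph{filtration} $F_t=\spn\{e_a:f_a\le t\}$, $t\in\R$, and the basis is said to be \emph{adapted} to $F$. The multiset of weights depends only on $F$. Any two filtrations have a common adapted basis, since any two flags do. We write $F_{<t}=\bigcup_{s<t}F_s$.

\begin{lemma}[Greedy algorithm]\label{lem:greedy}
Let $(\omega_i)$ be a finite family of vectors with weights $w_i\in\R$, and let $\Omega_s=\spn\{\omega_i:w_i>s\}$. Then
\[
\int_0^\infty\dim\Omega_s\,ds=\max_I\sum_{i\in I}w_i,
\]
where $I$ runs over the linearly independent subfamilies. The maximum is attained at $I$ if and only if $I$ has no element of negative weight and, for each $s\ge0$, its elements of weight greater than $s$ form a basis of $\Omega_s$.
\end{lemma}
\begin{proof}
We have $\sum_{i\in I}w_i\le\int_0^\infty\#\{i\in I:w_i>s\}\,ds\le\int_0^\infty\dim\Omega_s\,ds$, with equality exactly under the stated conditions. These are met by choosing vectors in order of decreasing weight.
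\end{proof}

\subsection{Algebraic geometry}\label{sec:ag}

Let $X\subseteq\CC^N$ be an irreducible variety of dimension $p\ge1$ defined over $\Bbbk$. We write $X^\circ$ for the open set of smooth points of the normalization of $X$ at which the map to $\CC^N$ is an immersion. It contains the smooth locus of $X$. Its tangent bundle $\mathcal{T}$ is a subbundle of $\mathcal{O}^N$, and its normal bundle is $\mathcal{N}=\mathcal{O}^N/\mathcal{T}$.

A $p$-dimensional model $M\subseteq\R^N$ is a connected real analytic submanifold, and its Zariski closure $X$ is irreducible of dimension $p$ and defined over $\R$ \cite[Chapter~8]{BCR}. The complexification of each germ of $M$ is a smooth analytic branch of $X$. Hence, as observed by Artin and Mazur \cite{AM}, $M$ lifts to $X^\circ(\R)$, and $\mathcal{T}$ restricts to the tangent bundle of $M$.

Let $K=\Bbbk(X)$ and let $L$ be an algebraic closure of $K$. The $\Bbbk$-derivations of $L$ form an $L$-vector space $\Der$ of dimension $p$. It is closed under commutators and acts on $L^N$ coordinatewise. The \emph{variation} of a subspace $S\subseteq L^N$ is
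\[
\var(S)\coloneqq\codim\{\partial\in\Der:\partial S\subseteq S\}.
\]
A subspace is defined over $K$ if and only if it is stable under $\operatorname{Gal}(L/K)$. It is then the same thing as a rational map, defined over $\Bbbk$, from $X$ to a Grassmannian. The differential of this map sends $\partial$ to the homomorphism $S\to L^N/S$, $s\mapsto\partial s$, so $\var(S)$ is the dimension of the image.

\subsection{Characteristic classes}\label{sec:cc}

For a smooth quasiprojective variety $Y$ over $\Bbbk$, let $\mathsf{A}(Y)$ denote either the Chow ring or the Grothendieck ring $K_0(Y)$. In the latter the Chern classes are $c_i(E)\coloneqq\gamma^i([E]-\rank E)$, so that $c_1(\lambda)=[\lambda]-1$ for a line bundle $\lambda$. Both theories satisfy the Whitney formula and the projective bundle theorem \cite{Fulton,FL}. We need two further standard facts.
\begin{enumerate}[\upshape(a)]
\item If $Y$ is covered by $m$ open sets on each of which $\lambda$ is trivial, then $c_1(\lambda)^m=0$. Indeed, this is a product of classes whose supports have empty intersection.
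\item If $\pi:Y'\to Y$ is projective and birational and $Y'$ is smooth, then $\pi^*$ is injective. This follows from the projection formula, with $\pi_*[Y']=[Y]$ and $R\pi_*\mathcal{O}_{Y'}=\mathcal{O}_Y$ respectively.
\end{enumerate}

\section{Families of subspaces}\label{sec:family}

We will show that a family of subspaces whose derivative has low slice rank stays close to a family with few parameters. The statement is reminiscent of the theorem of Wagner and Kazhdan--Polishchuk \cite{KP} on almost invariant subspaces, but we need linear bounds and our method is different. It follows Kempf \cite{Kempf} in obtaining rationality from the uniqueness of an optimal filtration, and Kempf and Ness \cite{KN} in converting optimality into an identity for Hermitian operators. We begin with the two estimates that will be applied to that identity.

Let $W=\bigoplus_{t\in[0,1]}W_t$ be a finite-dimensional Hermitian space with an orthogonal grading. An operator has \emph{degree} $s$ if it maps each $W_t$ into $W_{t+s}$. Call $\theta_1,\dots,\theta_m\in\End(W)$ an \emph{admissible system} if they are pairwise orthogonal, each has a positive degree and norm at most one, and every commutator $[\theta_i,\theta_j]$ lies in the span of those $\theta_l$ that have norm one. We set
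\begin{equation}\label{eq:ABDZ}
A=\sum_i\theta_i^*\theta_i,\qquad B=\sum_i\theta_i\theta_i^*,\qquad D=A-B,\qquad Z=A+B.
\end{equation}
These are Hermitian operators of degree zero.

\begin{lemma}[Trace inequality]\label{lem:trace}
Every admissible system satisfies $\tr Z^2\le3\tr D^2+2\tr Z$.
\end{lemma}
\begin{proof}
Let $\chi=\operatorname{Re}\sum_{i,j}\tr(\theta_i\theta_j\theta_i^*\theta_j^*)$. Expanding, we have
\[
\beta\coloneqq\sum_{i,j}\|[\theta_i,\theta_j]\|^2=2\tr(AB)-2\chi,\qquad
\beta'\coloneqq\sum_{i,l}\|[\theta_i^*,\theta_l]\|^2=\tr A^2+\tr B^2-2\chi .
\]
Thus $\beta'-\beta=\tr D^2$, an identity familiar from Bochner arguments for harmonic maps \cite{Sampson}.

The $\theta_j$ have positive degrees and the $\theta_j^*$ have negative degrees, so together they are pairwise orthogonal, with norms at most one. Moreover,
\[
\langle[\theta_i^*,\theta_l],\theta_j\rangle=\langle\theta_l,[\theta_i,\theta_j]\rangle,\qquad
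|\langle[\theta_i^*,\theta_l],\theta_j^*\rangle|=|\langle[\theta_l^*,\theta_i],\theta_j\rangle| .
\]
Bessel's inequality and the hypothesis on commutators therefore give
\[
\beta'\ge2\sum_{i,j,l}|\langle\theta_l,[\theta_i,\theta_j]\rangle|^2=2\beta .
\]
Hence $\beta\le\tr D^2$.

Next, $\chi$ is the real part of the trace of the product of the two operators $H\mapsto\sum_i\theta_iH\theta_i^*$ and $H\mapsto\sum_j\langle H,\theta_j\rangle\theta_j$ on $\End(W)$. Each has squared norm $\sum_{i,j}|\langle\theta_i,\theta_j\rangle|^2=\sum_i\|\theta_i\|^4$. By the Cauchy--Schwarz inequality, $\chi\le\sum_i\|\theta_i\|^2=\frac12\tr Z$. We conclude that
\[
\tr Z^2=\tr D^2+4\tr(AB)=\tr D^2+2\beta+4\chi\le3\tr D^2+2\tr Z.\qedhere
\]
\end{proof}

Write $W_{\mathrm{mid}}=\bigoplus_{0<t<1}W_t$ and $W_{\mathrm{end}}=W_0\oplus W_1$. In the next lemma one may think of the $\theta_i$ as a flow with net outflow $D$, and of (iii) as a small cut separating its sources from its sinks.

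\begin{lemma}[Size of a balanced system]\label{lem:flow}
Let $\theta_1,\dots,\theta_m$ be an admissible system and let $h\ge0$. Let $\Sigma^-\subseteq\Sigma\subseteq\Sigma^+$ be graded subspaces of $W$, with orthogonal projections $\Pi^-,\Pi,\Pi^+$. Suppose that
\begin{enumerate}[\upshape(i)]
\item $W_0\subseteq\Sigma\subseteq W_0\oplus W_{\mathrm{mid}}$;
\item $-I\preceq D\preceq I$, and $D=2\Pi-I$ on $W_{\mathrm{mid}}$;
\item $\dim\Sigma^+/\Sigma^-\le2h$, and $\sum_iz_i\theta_i$ maps $\Sigma^-$ into $\Sigma^+$ for all $z$ in a subspace of $\CC^m$ of codimension at most $h$.
\end{enumerate}
Then $\dim W_{\mathrm{mid}}\le18h$ and $\sum_i\|\theta_i\|^2\le27h$.
\end{lemma}
\begin{proof}
Let $Z_{\mathrm{end}}$ be the restriction of $Z$ to $W_{\mathrm{end}}$, and put $q=\dim W_{\mathrm{mid}}$, $u=\tr Z_{\mathrm{end}}$, $\varphi=\tr(\Pi D)$. On $W_0$ we have $B=0$, so $D=Z$. On $W_1$ we have $A=0$, so $D=-Z$. Thus $0\preceq Z_{\mathrm{end}}\preceq I$. Since $\tr D=0$, conditions (i) and (ii) give
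\[
2\varphi=\tr\bigl((2\Pi-I)D\bigr)=q+u .
\]
Let $H$ be the operator equal to $Z-I$ on $W_{\mathrm{mid}}$ and to zero on $W_{\mathrm{end}}$. As $\tr D^2=q+\tr Z_{\mathrm{end}}^2$, Lemma~\ref{lem:trace} yields
\[
\|H\|^2=\tr(Z^2-2Z)-\tr Z_{\mathrm{end}}^2+2u+q\le4q+2\tr Z_{\mathrm{end}}^2+2u\le8\varphi .
\]
By (ii), both $A$ and $B$ are $\preceq\frac12(Z+I)\preceq I+\frac12H$.

The map $z\mapsto(I-\Pi^+)(\sum_iz_i\theta_i)\Pi^-$ from $\CC^m$ to $\End(W)$ is a contraction, and its rank is at most $h$ by (iii). So $\sum_i\|(I-\Pi^+)\theta_i\Pi^-\|^2\le h$. It follows that
\begin{align*}
\varphi&=\sum_i\bigl(\|\theta_i\Pi\|^2-\|\Pi\theta_i\|^2\bigr)\le\sum_i\|(I-\Pi)\theta_i\Pi\|^2\\
&\le h+\tr\bigl((\Pi-\Pi^-)A\bigr)+\tr\bigl((\Pi^+-\Pi)B\bigr)\\
&\le h+\tr\bigl((\Pi^+-\Pi^-)(I+\tfrac12H)\bigr)\le3h+\tfrac12\sqrt{2h}\,\|H\|\le3h+2\sqrt{h\varphi}.
\end{align*}
Hence $\varphi\le9h$ and $q\le2\varphi\le18h$. Finally,
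\[
2\sum_i\|\theta_i\|^2=\tr Z=u+q+\tr H\le2\varphi+\sqrt{q}\,\|H\|\le6\varphi\le54h.\qedhere
\]
\end{proof}

We return to the notations $K$, $L$, $\Der$ of Section~\ref{sec:ag}.

\begin{theorem}[Integration of low slice rank]\label{thm:integrate}
Let $S\subseteq L^N$ be a subspace defined over $K$. Suppose there are $L$-subspaces $\mathcal{U}\subseteq\Der$ and $S^-\subseteq S\subseteq S^+$ such that
\[
\codim\mathcal{U}\le h,\qquad\dim S^+/S^-\le2h,\qquad\partial S^-\subseteq S^+\ \text{ for all }\partial\in\mathcal{U}.
\]
Then there is a subspace $S'\subseteq L^N$ defined over $K$ with $\dist(S,S')\le18h$ and $\var(S')\le27h$.
\end{theorem}
\begin{proof}
Fix $\tau=1/(N+2)$.

\textsc{Step I:} \emph{An optimal filtration.}\; For a filtration $F$ of $L^N$ and $s\ge0$, let
\[
\Der_s=\{\partial\in\Der:\partial F_t\subseteq F_{t+s}\text{ for all }t\}.
\]
These are $L$-subspaces and $[\Der_s,\Der_{s'}]\subseteq\Der_{s+s'}$. Define
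\[
\Phi(F)=\int_\tau^1\codim\Der_s\,ds+\int_0^1\dist(F_t,S)\,dt .
\]
Take an adapted basis $e_1,\dots,e_N$ with weights $f_a$, and define $\omega_{ab}\in\Der^*$ by $\partial e_b=\sum_a\omega_{ab}(\partial)e_a$. The annihilator of $\Der_s$ is spanned by the $\omega_{ab}$ with $f_a-f_b>s$. Also
\[
\dist(F_t,S)=\dim F_t-\dim S+2\dim\spn\{e_a^*|_S:f_a>t\}.
\]
By Lemma~\ref{lem:greedy},
\begin{equation}\label{eq:Phi}
\Phi(F)=\max_I\sum_{(a,b)\in I}(f_a-f_b-\tau)+2\max_J\sum_{a\in J}f_a-\sum_af_a+N-\dim S .
\end{equation}
Here $I$ runs over the sets for which $(\omega_{ab})_{(a,b)\in I}$ is linearly independent, and $J$ over the sets for which $(e_a^*|_S)_{a\in J}$ is a basis of $S^*$.

For a fixed basis, \eqref{eq:Phi} is a continuous convex function of $f\in[0,1]^N$, and only finitely many such functions occur as the basis varies. So $\Phi$ attains its minimum, and among the minimizers there is one with least $\sum_af_a^2$. It is unique: two of them have a common adapted basis, and averaging their weights would otherwise give a minimizer with smaller $\sum_af_a^2$. From now on $F$ is this filtration. The group $\operatorname{Gal}(L/K)$ acts on $L^N$, acts on $\Der$ by conjugation, and preserves $S$. It thus preserves $\Phi$, so every $F_t$ is defined over $K$.

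\textsc{Step II:} \emph{The first-order condition.}\; Let $W_t=F_t/F_{<t}$ and $W=\bigoplus_tW_t$. Let $\Sigma=\bigoplus_t(S\cap F_t)/(S\cap F_{<t})\subseteq W$, and define $\Sigma^\pm$ from $S^\pm$ in the same way. For $s>0$, an element of $\Der_s$ induces an operator of degree $s$ on $W$, which is $L$-linear by the Leibniz rule. This embeds $\mathfrak{n}_s\coloneqq\Der_s/\Der_{<s}$ in $\End(W)$, and
\begin{equation}\label{eq:lie}
[\mathfrak{n}_s,\mathfrak{n}_{s'}]\subseteq\mathfrak{n}_{s+s'} .
\end{equation}
Put $\mathfrak{n}=\bigoplus_{s\ge\tau}\mathfrak{n}_s$. The images of the spaces $\mathcal{U}\cap\Der_s$ form a subspace $\mathfrak{u}\subseteq\mathfrak{n}$, and
\begin{equation}\label{eq:cut}
\dim\mathfrak{n}/\mathfrak{u}\le h,\qquad\dim\Sigma^+/\Sigma^-\le2h,\qquad\mathfrak{u}\Sigma^-\subseteq\Sigma^+ .
\end{equation}

Take any homogeneous basis of $W$ and lift it to an adapted basis of $L^N$. Let $\mathcal{I}$ and $\mathcal{J}$ be the collections of sets attaining the two maxima in \eqref{eq:Phi}. By Lemma~\ref{lem:greedy}, a set $I$ is in $\mathcal{I}$ if and only if it consists of pairs with $f_a-f_b\ge\tau$, and the matrix entries $(a,b)\in I$ with $f_a-f_b=s$ restrict to a basis of $\mathfrak{n}_s^*$ for $s>\tau$ and to a linearly independent family in $\mathfrak{n}_\tau^*$ for $s=\tau$. Likewise, $\mathcal{J}$ indexes the nonzero Pl\"ucker coordinates of $\Sigma$.

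Let $\xi\in\R^N$ satisfy $\xi_a\ge0$ when $f_a=0$ and $\xi_a\le0$ when $f_a=1$. Differentiating \eqref{eq:Phi} in the direction $\xi$ gives
\begin{equation}\label{eq:first}
\max_{I\in\mathcal{I}}\sum_{(a,b)\in I}(\xi_a-\xi_b)+2\max_{J\in\mathcal{J}}\sum_{a\in J}\xi_a-\sum_a\xi_a\ge0 .
\end{equation}
In the first sum an index of weight $0$ can occur only as $b$, and an index of weight $1$ only as $a$.

First apply \eqref{eq:first} to a homogeneous basis that contains a basis of $\Sigma$. If its $a$th vector had weight $0$ and were not in $\Sigma$, then taking $\xi$ to be the $a$th unit vector would violate \eqref{eq:first}. If its $a$th vector had weight $1$ and were in $\Sigma$, then the negative of that unit vector would do so. Hence
\begin{equation}\label{eq:sandwich}
W_0\subseteq\Sigma\subseteq W_0\oplus W_{\mathrm{mid}},\qquad\text{that is,}\qquad F_0\subseteq S\subseteq F_{<1}.
\end{equation}
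So for every homogeneous basis, \eqref{eq:first} reads
\begin{equation}\label{eq:mu}
\mu(\xi)\coloneqq\max_{I\in\mathcal{I}}\sum_{(a,b)\in I}(\xi_a-\xi_b)+2\max_{J\in\mathcal{J}}\sum_{\substack{a\in J\\0<f_a<1}}\xi_a-\sum_{0<f_a<1}\xi_a+\sum_{f_a\in\{0,1\}}|\xi_a|\ge0 .
\end{equation}
In this form it holds for all $\xi\in\R^N$, because replacing a coordinate of the forbidden sign by zero does not increase $\mu$.

\textsc{Step III:} \emph{Balancing.}\; The data $W$, $\Sigma$, $\Sigma^\pm$, $\mathfrak{n}$, $\mathfrak{u}$ and their properties above involve only linear algebra over $L$. As an abstract field $L$ is isomorphic to $\CC$, being algebraically closed of characteristic zero and of the same cardinality. We fix such an isomorphism, and a Hermitian inner product on $W$ for which the $W_t$ are orthogonal.

Let $v_1,\dots,v_m$ be a homogeneous basis of $\mathfrak{n}$. For $g\in\prod_t\GL(W_t)$, let $\Gamma(g)$ be the Gram matrix of the operators $gv_ig^{-1}$. Let $E$ be the diagonal matrix whose $i$th entry is $1$ if $v_i\in\mathfrak{n}_\tau$ and $0$ otherwise. Let $\sigma$ be a Pl\"ucker vector of $\Sigma\cap W_{\mathrm{mid}}$. Define
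\begin{align*}
\rho(g)&=\log\det(I+g^*g)-\log|\det g|,\\
\Psi(g)&=\tfrac12\log\det\bigl(E+\Gamma(g)\bigr)+2\log\|g\sigma\|-\log|\det g_{\mathrm{mid}}|+\rho(g_{\mathrm{end}}),
\end{align*}
where the subscripts denote restriction to $W_{\mathrm{mid}}$ and $W_{\mathrm{end}}$. Both functions are smooth, and are unchanged when $g$ is multiplied on the left by a unitary operator of degree zero.

Let $\xi\ne0$ be a Hermitian operator of degree zero, with eigenvalues $\xi_a$ in a homogeneous orthonormal eigenbasis. By the Cauchy--Binet formula and the description of $\mathcal{I}$,
\[
\det\bigl(E+\Gamma(e^{t\xi})\bigr)=\sum_{I\in\mathcal{I}}\kappa_I\exp\Bigl(2t\sum_{(a,b)\in I}(\xi_a-\xi_b)\Bigr)\qquad\text{with all }\kappa_I>0 .
\]
There is a similar expansion of $\|e^{t\xi}\sigma\|^2$ indexed by $\mathcal{J}$, and $\rho(e^{t\xi})=\sum_a\log(2\cosh t\xi_a)$. Hence for $\varepsilon>0$ the function $t\mapsto(\Psi+\varepsilon\rho)(e^{t\xi})$ is convex, and as $t\to\infty$ its derivative tends to $\mu(\xi)+\varepsilon\sum_a|\xi_a|$, which is positive by \eqref{eq:mu}. The sets of unit vectors $\xi$ for which this derivative is positive at $t$ are open, increase with $t$, and cover the sphere. So one of them is the whole sphere. By polar decomposition, $\Psi+\varepsilon\rho$ attains its minimum at some $g=g_\varepsilon$.

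Change the basis within each $\mathfrak{n}_s$ so that the Hermitian form $E+\Gamma(g)$ becomes the identity and $\Gamma(g)$ becomes diagonal. This gives a homogeneous orthogonal basis $\theta_1,\dots,\theta_m$ of $g\mathfrak{n}g^{-1}$ with $\|\theta_i\|\le1$, and with equality in all degrees greater than $\tau$. By \eqref{eq:lie} every commutator lies in the span of the $\theta_l$ of degree greater than $\tau$, so this is an admissible system. Let $D$ be as in \eqref{eq:ABDZ} and let $\Pi$ be the orthogonal projection onto $g\Sigma$.

For a Hermitian $\eta$ of degree zero, differentiate along $e^{t\eta}g$ at $t=0$. The first term of $\Psi$ contributes
\[
\sum_i\langle[\eta,\theta_i],\theta_i\rangle=-\tr(\eta D).
\]
The next two contribute the trace of $\eta(2\Pi-I)$ on $W_{\mathrm{mid}}$. The derivative of $\rho$ is $\tr(\eta C)$, where $C=(gg^*-I)(gg^*+I)^{-1}$ satisfies $-I\preceq C\preceq I$. As $g$ is a critical point,
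\[
D=2\Pi-I+\varepsilon C\ \text{ on }W_{\mathrm{mid}},\qquad D=(1+\varepsilon)C\ \text{ on }W_{\mathrm{end}} .
\]

The operators $\theta_i$, the subspaces $g\Sigma$ and $g\Sigma^\pm$, and the subspace $\{z\in\CC^m:\sum_iz_i\theta_i\in g\mathfrak{u}g^{-1}\}$ all range over compact sets. Pass to a limit along a sequence $\varepsilon\to0$. The $\theta_l$ of degree greater than $\tau$ remain orthonormal and their span still contains all commutators, so the limit is an admissible system. It satisfies condition (i) of Lemma~\ref{lem:flow} by \eqref{eq:sandwich}, condition (ii) by the last display, and condition (iii) by \eqref{eq:cut}. Therefore
\begin{equation}\label{eq:bounds}
\dim F_{<1}/F_0=\dim W_{\mathrm{mid}}\le18h,\qquad\codim\Der_\tau=\sum_{s>\tau}\dim\mathfrak{n}_s\le\sum_i\|\theta_i\|^2\le27h .
\end{equation}

\textsc{Step IV:} \emph{A gap in the weights.}\; The weights of $F$ divide $[0,1]$ into at most $N+1$ intervals, one of which is longer than $\tau$. Let $t$ be its left endpoint and put $S'=F_t=F_{t+\tau}$. This subspace is defined over $K$ and preserved by $\Der_\tau$. Both $S$ and $S'$ lie between $F_0$ and $F_{<1}$. The theorem now follows from \eqref{eq:bounds}.
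\end{proof}

\section{Varieties of subexponential degree}\label{sec:scroll}

Let $x$ be a smooth point of a variety $X\subseteq L^N$, with tangent space $T$. The \emph{second fundamental form} is the symmetric bilinear map $\II:T\times T\to L^N/T$ determined by
\begin{equation}\label{eq:II}
d\phi_x\bigl(\II(u,v)\bigr)=-d^2\phi_x(u,v)\qquad\text{for all polynomials $\phi$ vanishing on $X$}.
\end{equation}
It is classical that if the quadrics of $\II$ at a general point have a common linear factor and are not all proportional, then $X$ is a scroll over a curve; see \cite{GH} and the account in \cite{HR}. We will instead use that their common zero set has small codimension. The second half of the next proof is a symmetric version of the tangent space arguments used to bound slice rank in \cite{AKZ,CM}.

\begin{lemma}[Slice rank of the second fundamental form]\label{lem:II}
Let $X\subseteq L^N$ be irreducible of degree $d$ over an algebraically closed field of characteristic zero, and let $h=\lfloor\log_2d\rfloor$. At every smooth point there is a subspace $U\subseteq T$ of codimension at most $h$ such that $\II(U,U)$ spans a space of dimension at most $h$.
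\end{lemma}
\begin{proof}
Let $p=\dim X$ and take the point to be the origin. Let $c$ be the codimension in $T$ of the cone $C=\{v:\II(v,v)=0\}$. If $c=0$ we may take $U=T$. Otherwise choose a $c$-dimensional subspace $T'\subseteq T$ with $T'\cap C=\{0\}$. For general linear forms $\nu_1,\dots,\nu_c$ on $L^N/T$, the quadrics $\nu_i(\II(v,v))$ have no common zero in $T'\setminus\{0\}$. Choose also $p-c$ linear forms on $L^N$ that cut out $T'$ in $T$.

Restricted to $X$, these $p$ linear forms have $c$ quadratic and $p-c$ linear initial forms at the origin, with no common nontrivial zero. The origin is thus an isolated common zero of multiplicity $2^c$. By B\'ezout's theorem \cite[Sections~12.3 and 12.4]{Fulton}, $2^c\le d$, so $c\le h$.

Let $v$ be a smooth point of a reduced component of $C$ of codimension $c$, and let $U$ be the tangent space of that component at $v$. For $u\in U$ there is a formal arc $v+tu+t^2w+\cdots$ in $C$. The coefficients of $t$ and $t^2$ in the equation of $C$ give
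\[
\II(v,u)=0,\qquad\II(u,u)=-2\,\II(v,w).
\]
The first shows that $\dim\II(v,T)\le c$. The second shows, by polarization, that $\II(U,U)\subseteq\II(v,T)$.
\end{proof}

To an affine subspace $\Lambda\subseteq\CC^N$ we attach the linear subspace $\widehat\Lambda\subseteq\CC^{N+1}$ spanned by $\Lambda\times\{1\}$. We write $\widehat T_x$ for the subspace so attached to the affine tangent space $x+T_xX$.

\begin{theorem}[Structure of varieties of subexponential degree]\label{thm:scroll}
Let $X\subseteq\CC^N$ be an irreducible variety of dimension $p$ and degree $d$ defined over $\Bbbk$, and let $h=\lfloor\log_2d\rfloor$. There are an integer $m$ and a rational map $x\mapsto\Lambda_x$, defined over $\Bbbk$, from $X$ to the variety of affine $m$-planes in $\CC^N$, such that for general $x$
\[
x\in\Lambda_x,\qquad\dist(\widehat\Lambda_x,\widehat T_x)\le18h,
\]
and such that the dimension $b$ of its image satisfies
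\[
b\le45h,\qquad m+b\le p+45h .
\]
In particular $m\le p+18h$, and $X$ has codimension at most $45h$ in the scroll $\overline{\bigcup_x\Lambda_x}$.
\end{theorem}
\begin{proof}
Let $x\in K^N$ be the generic point of $X$, regarded as a smooth point of $X$ over $L$, and let $T\subseteq L^N$ be the tangent space there. It is defined over $K$, and $\partial\mapsto\partial x$ is an isomorphism $\Der\to T$. For $v\in T$, applying $\partial$ to $d\phi_x(v)=0$ and comparing with \eqref{eq:II} shows that $\II(\partial x,v)=\partial v \bmod T$.

Let $U$ be as in Lemma~\ref{lem:II}. Theorem~\ref{thm:integrate} applies with $S=T$, $S^-=U$, $S^+/T=\spn\II(U,U)$, and $\mathcal{U}=\{\partial:\partial x\in U\}$. Let $S'$ be the resulting subspace and put $\Lambda=x+S'$. Then $\dist(\widehat\Lambda,\widehat T)=\dist(S',T)\le18h$. A derivation $\partial$ preserves $\widehat\Lambda$ whenever $\partial S'\subseteq S'$ and $\partial x\in S'$. Hence
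\[
b=\var(\widehat\Lambda)\le27h+\dim T/(T\cap S')\le45h,
\]
and $m+b\le27h+\dim(T+S')\le p+45h$.
\end{proof}

Since the theorem concerns only general points, it holds equally for projective varieties.

\section{Normal bundle of an affine variety}\label{sec:normal}

We keep the notations of Theorem~\ref{thm:scroll}. If $x\mapsto\Lambda_x$ were a morphism on $X^\circ$, then together with a general linear projection it would immerse $X^\circ$ in a space of dimension $p+O(h)$, and one would expect \eqref{eq:chern} to follow. But it is only a rational map, and characteristic classes could be concentrated where it is undefined. We will rule this out by comparing $\widehat\Lambda$ with $\widehat T$, which is defined everywhere on $X^\circ$.

Let $P$ be the bundle of lines in $\mathcal{T}$ over $X^\circ$, and let $\lambda\subseteq\mathcal{T}\subseteq\mathcal{O}^N$ be the tautological line bundle on $P$. Pullbacks of bundles will often be denoted by the same letters.

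\begin{proposition}[Covering of the tangent directions]\label{prop:cover}
There are a smooth variety $P'$, a projective birational morphism $P'\to P$, and a cover of $P'$ by at most $p+200h$ open sets on each of which $\lambda$ is trivial, all defined over $\Bbbk$.
\end{proposition}
\begin{proof}
Let $\psi:P\to\mathbb{P}^{N-1}$ be the morphism given by $\lambda\subseteq\mathcal{O}^N$. We will use two observations. First, a subvariety whose image under $\psi$ has dimension at most $e$ is covered by $e+1$ open sets on which $\lambda$ is trivial, since $e+1$ general linear forms have no common zero on the closure of that image. Second, a projective variety $Y$ is covered by $\dim Y+1$ open sets trivializing any given line bundle. Indeed, a line bundle is trivial near any finite set of points, so each new open set can be made to lower the dimension of what remains uncovered.

If $b=0$, then $X$ lies in an $m$-plane and the first observation gives a cover by $m$ sets. Assume that $b>0$, and let $\delta\le18h$ be the general value of $\dist(\widehat\Lambda_x,\widehat T_x)$.

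Let $\mathbb{G}$ be the Grassmannian of $(m+1)$-planes in $\CC^{N+1}$, with tautological subbundle $\mathcal{S}$ and quotient bundle $\mathcal{Q}$. The differential of $\widehat\Lambda$ defines a rational map from $P$ to the bundle of lines in $T\mathbb{G}=\Hom(\mathcal{S},\mathcal{Q})$, and its image has dimension at most $2b-1$. On the closure of the image we have a tautological line bundle $\mu$ and a homomorphism
\[
\alpha:\mu\otimes\mathcal{S}\to\mathcal{Q}.
\]
Let $r$ be its generic rank. By Hironaka's theorems \cite{Hironaka}, this closure has a smooth projective resolution $Y$ on which the ideal of $j\times j$ minors of $\alpha$ is the ideal of a divisor $D_j$, for each $j=0,\dots,r$. Choose a smooth $P'$, projective and birational over $P$, on which the dominant map $\phi:P'\to Y$ is a morphism. Put
\[
e=\dim Y+m+\delta-1 .
\]

The vector $\widehat x=(x,1)$ is a regular section of $\mathcal{S}$ on $P'$. Its derivative along a tangent vector $v$ is $(v,0)$. So the homomorphism $\alpha_v\coloneqq d\widehat\Lambda(v)$ satisfies
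\begin{equation}\label{eq:position}
\alpha_v(\widehat x)=(v,0)\bmod\mathcal{S}.
\end{equation}

\textsc{Case I:} $r\le\delta$.\; By \eqref{eq:position}, for general $z\in P'$ the line $\lambda_z\times\{0\}$ lies in the preimage in $\CC^{N+1}$ of the image of $\alpha$. This subspace depends only on $\phi(z)$ and has dimension at most $m+1+\delta$. It contains $\widehat x$, so it meets $\CC^N\times\{0\}$ in dimension at most $m+\delta$. Hence $\dim\psi(P')\le e$, and $e+1$ open sets suffice.

\textsc{Case II:} $r>\delta$.\; The differential of $\widehat\Lambda$ is a nonzero rational section of $\lambda^{-1}\otimes\phi^*\mu$. Let $\Delta$ be its divisor and put
\[
G=\Delta+\phi^*(D_{\delta+1}-D_\delta).
\]
Then $\lambda(G)\cong\phi^*\bigl(\mu(D_{\delta+1}-D_\delta)\bigr)$. By the second observation, the complement of the support of $G$ is covered by $\dim Y+1$ open sets on which $\lambda$ is trivial. We claim that every component of $G$ has image of dimension at most $e$ under $\psi$. This may be checked over $\CC$.

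Let $\Gamma\subseteq P'$ be a prime divisor, $R$ its local ring, $\varpi$ a uniformizer, and $v$ a generator of $\lambda$ over $R$. The matrix of $\alpha_v$ has entries in the fraction field of $R$. By the Smith normal form, there are bases $(s_j)$ of $\mathcal{S}_R$ and $(q_j)$ of $\mathcal{Q}_R$ and integers $a_1\le\dots\le a_r$ such that
\[
\alpha_v(s_j)=\varpi^{a_j}q_j\ \text{ for }j\le r,\qquad\alpha_v(s_j)=0\ \text{ for }j>r .
\]
The sum $a_1+\dots+a_j$ is the multiplicity of $\Gamma$ in $j\Delta+\phi^*D_j$. So the multiplicity of $\Gamma$ in $G$ is $a_{\delta+1}$.

We first show that $a_{\delta+1}\ge0$. At the generic point of $P'$, the homomorphisms $d\widehat\Lambda(v)$ and $d\widehat T(v)$ induce the same map
\[
\widehat\Lambda\cap\widehat T\to\mathcal{O}^{N+1}/(\widehat\Lambda+\widehat T),
\]
because both are obtained by differentiating sections. Give the source and target the lattices induced by $R^{N+1}$. Since $\widehat T$ is a subbundle on all of $X^\circ$, the homomorphism $d\widehat T(v)$ is regular along $\Gamma$, so this map takes the first lattice into the second. The first lattice is a direct summand of $\mathcal{S}_R$, the second is a free quotient of $\mathcal{Q}_R$, and the two coranks add up to $\delta$. Thus, in suitable bases, all entries of $\alpha_v$ outside a total of $\delta$ rows and columns lie in $R$. In particular $\alpha_v$ is the sum of a matrix over $R$ and a matrix of rank at most $\delta$. The module
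\[
(\alpha_v\mathcal{S}_R+\mathcal{Q}_R)/\mathcal{Q}_R\cong\bigoplus_{a_j<0}R/\varpi^{-a_j}R
\]
is therefore generated by $\delta$ elements, and so $a_{\delta+1}\ge0$.

Now let $\Gamma$ be a component of $G$, so that $a_{\delta+1}>0$. Let $i\le\delta$ be the number of $j$ with $a_j\le0$. Since $\widehat x\in\mathcal{S}_R$, equation \eqref{eq:position} shows that the class of $(v,0)$ in $\mathcal{Q}_R/\varpi\mathcal{Q}_R$ lies in the span of $q_1,\dots,q_i$. This span depends only on the image point in $Y$. Indeed, $\bigwedge^i\alpha$ divided by a local equation of $D_i$ is a regular homomorphism on $Y$, and since $a_i<a_{i+1}$ when $i>0$, its image at the generic point of $\Gamma$ is the line spanned by $q_1\wedge\dots\wedge q_i$. So for general $z\in\Gamma$, the line $\lambda_z\times\{0\}$ lies in a subspace of dimension $m+1+i$ that contains $\widehat x$ and depends only on $\phi(z)$. As in \textsc{Case I}, $\dim\psi(\Gamma)\le e$. This proves the claim, and $e+1$ further open sets cover the support of $G$.

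In both cases the number of open sets is at most
\[
(e+1)+(\dim Y+1)\le(m+b)+3b+\delta\le p+45h+135h+18h\le p+200h.\qedhere
\]
\end{proof}

\begin{theorem}[Vanishing of normal classes]\label{thm:chern}
Let $X\subseteq\CC^N$ be an irreducible variety of degree $d$ defined over $\Bbbk$. Then $c_i(\mathcal{N})=0$ for all $i>200\log_2d$, both in the Chow ring and in the Grothendieck ring of $X^\circ$ over $\Bbbk$.
\end{theorem}
\begin{proof}
Let $\zeta=-c_1(\lambda)\in\mathsf{A}(P)$. By Proposition~\ref{prop:cover} and the facts (a) and (b) of Section~\ref{sec:cc}, $\zeta^{p+200h}=0$. The Whitney formula for Chern polynomials gives
\[
c_t(\mathcal{T}/\lambda)=c_t(\mathcal{T})(1-\zeta t)^{-1},\qquad c_t(\mathcal{N})\,c_t(\mathcal{T}/\lambda)=(1-\zeta t)^{-1}.
\]
By the first identity and the projective bundle theorem, the classes $c_j(\mathcal{T}/\lambda)$, $j=0,\dots,p-1$, form a basis of $\mathsf{A}(P)$ over $\mathsf{A}(X^\circ)$. By the second,
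\[
\zeta^{p-1+i}=\sum_{j=0}^{p-1}c_{p-1+i-j}(\mathcal{N})\,c_j(\mathcal{T}/\lambda).
\]
For $i>200h$ the left side is zero, and hence so is the coefficient $c_i(\mathcal{N})$ of the last basis element.
\end{proof}

The dual Stiefel--Whitney classes $\overline{w}_i$ and the dual Pontryagin classes $\overline{p}_j$ of a manifold are those of its stable normal bundle. Together with Atiyah's $\gamma$-operations \cite{Atiyah}, they are the classical obstructions to immersions of small codimension. They turn out to bound the logarithm of the degree in the same way.

\begin{corollary}[Degree in Nash's theorem]\label{cor:nash}
Let $M$ be a closed connected manifold of dimension $p\ge1$. Suppose that $\overline{w}_i(M)\ne0$, or that $i$ is even and $\overline{p}_{i/2}(M)\ne0$, or that $\gamma^i(p-[TM\otimes\CC])\ne0$ in the complex $K$-theory of $M$. Then
\[
\mdeg(M)\ge2^{i/200}.
\]
\end{corollary}
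\begin{proof}
Lift a model of $M$ to $X^\circ(\R)$ as in Section~\ref{sec:ag}. The Borel--Haefliger cycle map \cite{BH} sends the Chow class $c_i(\mathcal{N})$ to $\overline{w}_i(M)$. For even $i$, the complex cycle map followed by restriction to $M$ sends it to $\pm\overline{p}_{i/2}(M)$. Restriction of vector bundles to $M$ commutes with exterior powers, and so sends $c_i(\mathcal{N})\in K_0(X^\circ)$ to $\gamma^i(p-[TM\otimes\CC])$. Now apply Theorem~\ref{thm:chern} with $\Bbbk=\R$.
\end{proof}

If $p$ is a power of two, then $\overline{w}_{p-1}(\R\mathrm{P}^p)\ne0$, while the projection model of $\R\mathrm{P}^p$ has degree $2^p$. So the constant $200$ in Theorem~\ref{thm:chern} cannot be replaced by any constant less than $1$. Since Theorem~\ref{thm:chern} was deduced from Theorem~\ref{thm:scroll} with a linear loss, the order $\log d$ is best possible there too.

\section{Minimal degree of $\Gr(k,\R^n)$ and $\Gr(k,\CC^n)$}\label{sec:grass}

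It remains to find a nonzero normal class of degree proportional to $k(n-k)$. Stiefel--Whitney classes will not serve for all $k$ and $n$; for example, they all vanish on $\Gr(1,\R^n)$ when $n$ is a power of two. We will use $K$-theory for real projective spaces and Pontryagin classes in all other cases.

\begin{lemma}\label{lem:box}
Let $Q\in\mathbb{Q}[u_1,\dots,u_a]$ have degree at most $r$ in each variable, let $e\ge1$, and suppose that $Q$ is not in the ideal $\langle(1-u_1)^e,\dots,(1-u_a)^e\rangle$. Then for every integer $\ell\ge2r$, the power series $Q\prod_i(1-u_i)^{-e}$ contains a monomial all of whose exponents lie in $[\ell-r,\ell]$.
\end{lemma}
\begin{proof}
For $0\le s\le r\le j$, the coefficient of $u^j$ in $u^s(1-u)^{-e}$ is
\[
\binom{j-s+e-1}{e-1}=\frac{(j-r+e-1)!}{(e-1)!\,j!}\cdot\biggl[\frac{(j-s+e-1)!}{(j-r+e-1)!}\cdot\frac{j!}{(j-s)!}\biggr].
\]
The first factor is positive and independent of $s$, and the bracket is a polynomial in $j$ of degree $r$. So for $j_1,\dots,j_a\ge r$, the coefficient of $u_1^{j_1}\cdots u_a^{j_a}$ in our series is a positive function times a polynomial of degree at most $r$ in each $j_i$. If it vanishes at all integer points of $[\ell-r,\ell]^a$, then it vanishes whenever $j_1,\dots,j_a\ge r$.

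Consider the linear map $\mathbb{Q}[u]\to\mathbb{Q}[j]$, $u^s\mapsto\binom{j-s+e-1}{e-1}$. Its kernel is $\langle(1-u)^e\rangle$, so the kernel of its $a$th tensor power is $\langle(1-u_1)^e,\dots,(1-u_a)^e\rangle$. The vanishing above would put $Q$ in this kernel.
\end{proof}

\begin{proposition}[Dual Pontryagin classes of the Grassmannian]\label{prop:pontryagin}
Let $k\le n/2$, and let $a,b$ be positive integers with $24a\le b\le(n-k)/2$. Let $M=\Gr(k,\R^n)$ with $2a\le k$, or $M=\Gr(k,\CC^n)$ with $a\le k$. Then $\overline{p}_{i/2}(M)\ne0$ for some even $i\ge ab/2$.
\end{proposition}
\begin{proof}
Map $\Gr(a,\CC^{a+b})$ to $M$ by adding a fixed subspace of dimension $t$. Here $t=k-a$ in the complex case, and in the real case $t=k-2a$ and we first identify $\CC^{a+b}$ with $\R^{2a+2b}$. Let $\mathcal{S}$ be the tautological bundle on $\Gr(a,\CC^{a+b})$, and let $x_1,\dots,x_a$ be the Chern roots of $\mathcal{S}^*$. Up to trivial summands, $TM\otimes\CC$ pulls back to
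\[
e(\mathcal{S}+\mathcal{S}^*)-(\mathcal{S}+\mathcal{S}^*)^{\otimes2}\qquad\text{or}\qquad e(\mathcal{S}+\mathcal{S}^*)-2\,\mathcal{S}\otimes\mathcal{S}^*
\]
in the real and complex case respectively, where $e=n-2t\ge2a$. So $c(TM\otimes\CC)^{-1}$ pulls back to $g=H\prod_j(1-x_j^2)^{-e}$, where respectively
\[
H=\prod_{j,l=1}^a\bigl(1-(x_j+x_l)^2\bigr)\bigl(1-(x_j-x_l)^2\bigr)\qquad\text{or}\qquad H=\prod_{j,l=1}^a\bigl(1-(x_j-x_l)^2\bigr).
\]
Let $V=\prod_{j<l}(x_j-x_l)$. The Schur polynomials whose diagrams fit in an $a\times b$ rectangle form a basis of the rational cohomology of $\Gr(a,\CC^{a+b})$, and the others vanish there. By the bialternant formula, the degree $i$ part of $g$ is nonzero in cohomology if $gV$ contains a monomial of degree $i+\binom a2$ with all exponents less than $a+b$.

Since $H(1,\dots,1)\ne0$, the lowest order part of $HV$ in the variables $x_j-1$ is a nonzero multiple of $V$. It contains the monomial $\prod_j(x_j-1)^{a-j}$, whose exponents are less than $e$. So $HV$ is not in the ideal generated by the $(1-x_j)^e$, and hence not in the one generated by the $(1-x_j^2)^e$. Write
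\[
HV=\sum_{\epsilon\in\{0,1\}^a}x^\epsilon\,Q_\epsilon(x_1^2,\dots,x_a^2).
\]
As $HV$ has degree less than $9a$ in each variable, some $Q_\epsilon$ satisfies the hypotheses of Lemma~\ref{lem:box} with $r=5a$. Take $\ell=\lfloor(a+b)/2\rfloor-1\ge10a$. Then $gV$ contains a monomial with all exponents between $2\ell-10a\ge b-9a-3$ and $2\ell+1<a+b$. The corresponding $i$ satisfies
\[
i\ge a(b-9a-3)-\binom a2\ge a(b-12a)\ge ab/2,
\]
and it is even because $g$ has only terms of even degree.
\end{proof}

We can now prove \eqref{eq:main}.

\begin{theorem}[Minimal degree of the Grassmannian]\label{thm:main}
Let $0<k<n$ and $\mathbb{F}=\R$ or $\CC$. Every model of $\Gr(k,\mathbb{F}^n)$ has degree at least $2^{ck(n-k)}$, where $c=10^{-5}$. The model given by orthogonal projection matrices has degree at most $9^{k(n-k)}$.
\end{theorem}
\begin{proof}
Let $q=k(n-k)$. We may assume that $k\le n/2$. A model of degree one would be a nonempty compact open subset of an affine space of positive dimension, so every model has degree at least two. For the lower bound we may thus assume that $q>10^5$, and then $n-k>300$. By Corollary~\ref{cor:nash}, it suffices to find a nonzero class with $i\ge q/500$.

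\textsc{Case I:} $\mathbb{F}=\CC$ or $k\ge2$.\; Take $a=\lceil k/100\rceil$ and $b=\lfloor(n-k)/2\rfloor$. Then $a\le k$, and $2a\le k$ if $k\ge2$. Also $24a\le0.24(n-k)+24\le b$ and $b\ge0.4(n-k)$. Proposition~\ref{prop:pontryagin} gives a nonzero class with $i\ge ab/2\ge q/500$.

\textsc{Case II:} $\mathbb{F}=\R$ and $k=1$.\; Here $M=\R\mathrm{P}^q$, and we argue as in \cite{Atiyah}. Let $1+\sigma$ be the class of the complexified tautological line bundle. Then $\sigma^2=-2\sigma$, and $\sigma$ has additive order $2^{\lfloor q/2\rfloor}$ by \cite[Theorem~7.3]{Adams}. Since $q-[TM\otimes\CC]=-(q+1)\sigma$,
\[
\gamma^i(q-[TM\otimes\CC])=\binom{-q-1}{i}\sigma^i=\pm\binom{q+i}{i}2^{i-1}\sigma .
\]
By Kummer's theorem, the $2$-adic valuation of $\binom{q+i}{i}$ is at most $\log_2(q+i)$. For $i=\lceil q/4\rceil$ we have $i-1+\log_2(q+i)<\lfloor q/2\rfloor$, so this class is nonzero.

For the upper bound, the Zariski closure of the projection model consists of the idempotents of rank $k$ in $\CC^{n\times n}$ if $\mathbb{F}=\CC$, and of the symmetric ones if $\mathbb{F}=\R$. The idempotents whose image is a graph over $\CC^k$ form a dense open subset in either case, and are parametrized bijectively by
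\[
\begin{bmatrix}I\\A\end{bmatrix}\begin{bmatrix}I-BA&B\end{bmatrix},\qquad A\in\CC^{(n-k)\times k},\quad B\in\CC^{k\times(n-k)}.
\]
Such a matrix is symmetric if and only if the $q$ equations $B=(I-BA)A^\tp$ hold. In either case, the points of a general linear section of complementary dimension are thus isolated solutions of $2q$ equations of degree at most three in $2q$ unknowns. By B\'ezout's theorem there are at most $9^q$ of them.
\end{proof}

\section{Conclusion}

The exponential degree found in \cite{LY} is a property of the Grassmannian as a smooth manifold, and not of the equations chosen for it. Among all real algebraic models, equivariant or not, the projection model has the least degree up to a constant factor in the exponent. The same is true of the involution model, which differs from it by an affine change of coordinates.

We have not determined $\mdeg(\Gr(k,\R^n))$ exactly, nor whether the projection model attains it, and we have not tried to optimize the constants. A natural next question is whether Theorem~\ref{thm:chern} holds with $1$ in place of $200$. If so, then whenever $p$ is a power of two, the projection model of $\R\mathrm{P}^p$ would have the least possible degree up to a factor of two.

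\end{document}
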